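\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newcommand{\OO}{{\mathcal O}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ff}{{\mathbf f}}
\newcommand{\Res}{\mathop{\rm Res}\limits}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The mirror formula for subvarieties of arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a smooth subvariety of codimension $r$ in a smooth complex projective variety $X$, with normal bundle $N$, and let $L$ be a nef line bundle whose sections cut out $Y$. We prove a mirror formula that relates the genus zero Gromov-Witten invariants of $Y$ and $X$, without assuming that $Y$ is the zero locus of a regular section of a vector bundle. If $c_1(N)-(r-1)L$ is nef, the formula produces a family of points on Givental's cone of $Y$ from the invariants of $X$ alone. Under a condition on the Chern classes of $N$ that always holds for $r\le 2$, this determines all genus zero invariants of $Y$ with insertions from $X$. We show that the constant $r-1$ is optimal for every $r$, and that ampleness of $N$ is not sufficient.
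\end{abstract}

\maketitle

The mirror formula, or quantum Lefschetz theorem, computes genus zero Gromov-Witten invariants of a hypersurface $Y$ from those of the ambient variety $X$. One multiplies the degree $\beta$ part of the generating function of $X$ by $\prod_{j=1}^{Y\cdot\beta}(Y+jz)$ and then changes variables. The formula goes back to \cite{Gi1} and \cite{LLY}. Gathmann \cite{Ga} derived it from relative invariants, for any $X$ and any very ample $Y$ with $-K_Y$ nef. Coates and Givental \cite{CG} removed the condition on $K_Y$, and their theory applies to the zero locus of a regular section of any convex vector bundle (see also \cite{C}). There are now versions for GIT quotients \cite{CK}, for non-convex line bundles on toric orbifolds \cite{W}, and in higher genus \cite{FL1}, \cite{FL2}.

These results start from a presentation of $Y$ by as many equations as its codimension. Most subvarieties have no such presentation, and we know of no formula for them apart from special cases, such as the Pfaffian threefold treated in \cite{T}. (Iritani's theorem \cite{I} describes the blow-up of $X$ along any smooth $Y$, but takes the invariants of both $X$ and $Y$ as input.) The aim of this paper is to prove a mirror formula for all smooth subvarieties, and to find out when it determines their invariants.

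So let $i:Y\to X$ be the inclusion of a smooth subvariety of codimension $r\ge1$, with normal bundle $N$. Fix a nef line bundle $L$ on $X$ such that $L-E$ is nef on the blow-up of $X$ along $Y$, where $E$ is the exceptional divisor. Such an $L$ always exists: the second condition holds if $Y$ is cut out as a scheme by any number of sections of $L$. We write $H^*$ for even cohomology with rational coefficients, and set
\[ e(x)=x^r+c_1(N)x^{r-1}+\cdots+c_r(N). \]
By the \emph{classical data} we mean the rings $H^*(X)$ and $H^*(Y)$ with their integrals, the map $i^*$, and the Chern classes of $X$, $Y$ and $L$.

Here is the idea. A curve of class $\beta$ with no component in $Y$ meets $Y$ in a scheme of length at most $d=L\cdot\beta$. In \cite{Ga} curves are forced into a hypersurface by raising their multiplicity at one point. In higher codimension it is more economical to require that a moving divisor of degree $k$ on the curve be mapped into $Y$. This is a condition of codimension $(r-1)k$, whereas lying in $Y$ has codimension $c_1(N)\cdot\beta+r$. Comparing the two numbers for $k=d+1$ and for all multiples of $\beta$ suggests the hypothesis
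\begin{equation}\label{pos}
\big(c_1(N)-(r-1)L\big)\cdot C\ge0\qquad\text{for all rational curves $C\subset Y$.}
\end{equation}

Our formula (theorem \ref{main}) does not need (\ref{pos}), but explains its role. It involves classes $I_{\beta,k}$ on $X$, which are Gromov-Witten invariants of $X$ and which one may think of as counting $k$-secant curves. It also involves polynomials $G_\beta(\xi)$ with coefficients on $Y$, which are Gromov-Witten invariants of $Y$ twisted by $N\otimes L^{-1}$. The formula states that
\begin{align}
G_\beta(-mz)&=\prod_{j=1}^m e(jz)\cdot i^*I_{\beta,d-m}&&(0\le m\le d),\label{down}\\
I_{\beta,d+m}&=i_*\Big(\prod_{j=1}^{m-1}e(-jz)\cdot G_\beta(mz)\Big)&&(m\ge1).\label{up}
\end{align}
For a hypersurface and $L=\OO(Y)$ one can take $G_\beta$ constant, and the case $m=d$ of (\ref{down}) is the usual mirror formula. In general (\ref{down}) gives $d+1$ values of $G_\beta$. Hypothesis (\ref{pos}) ensures that $G_\beta$ has degree at most $d$, so that it can be found by interpolation. This leads to the following result.

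\begin{theorem}\label{intro}
Assume (\ref{pos}).
\begin{enumerate}
\item[(i)] The series of corollary \ref{mirror}, which is computed from the genus zero invariants of $X$ and the classical data, is a family of points on Givental's cone of $Y$, parametrized by $H^*(X)$.
\item[(ii)] Let $\RR\subset H^*(Y)$ be the ring generated by $i^*H^*(X)$ and the Chern classes of $N$. If $\RR$ is generated by $i^*H^*(X)$ and one of these classes, then the same data determine all genus zero descendant invariants of $Y$ with insertions in $\RR$.
\end{enumerate}
For every $r\ge1$ and $\epsilon>0$, statement (ii) becomes false if $r-1$ is replaced by $r-1-\epsilon$ in (\ref{pos}). It also becomes false, already for surfaces in $\PP^5$, if (\ref{pos}) is replaced by the ampleness of $N$.
\end{theorem}

As usual, invariants of $Y$ are summed over all curve classes with the same image in $X$. No assumption is made on $K_X$ or $K_Y$. Since $c_r(N)=i^*[Y]$, the condition on $\RR$ holds if $r\le2$. It also holds if $K_Y$ comes from $X$ and either $r=3$ or $\dim Y=3$, and by Barth's theorem \cite{Ba} if $X$ is a projective space and $\dim Y\ge3r-4$. We do not know whether it can be dropped.

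Hypothesis (\ref{pos}) holds for all nef hypersurfaces. It also holds for the smooth Pfaffian loci of skew matrices of linear forms of size $2k+1$ (where $r=3$, $L=kH$, $c_1(N)=(2k+1)H$), and for the spinor tenfold in $\PP^{15}$ (where $r=5$, $L=2H$, $c_1(N)=8H$). Complete intersections of very unequal degrees can violate it, and should be treated one hypersurface at a time.

The proof is given in section \ref{sec-main}. It uses localization on the blow-up of $\PP(L\oplus\OO)$ along $Y$. For a hypersurface and $L=\OO(Y)$ this is the deformation to the normal cone, and the idea of using it in this way is due to Fan and Lee \cite{FL1}. Our main observation is that twisting by $L$ keeps the relevant curves away from the blow-up of $X$, whose invariants are unknown. The recursion in terms of residues follows Givental \cite{Gi1} and Brown \cite{Br}, and we shift the equivariant parameter as in \cite{I} and \cite{IK}. In section \ref{sec-ex} we recover the hypersurface case, count lines on Pfaffian threefolds, and construct the counterexamples. Two formal lemmas about Givental's cones are proved in the appendix.

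\section{The mirror transformation}\label{sec-main}

Throughout, $\beta$ runs over the effective classes in $H_2(X)/$torsion, and $\tau$ is a general element of $H^*(X)$ whose coordinates are formal variables. For $Z=X$ or $Z=Y$ we work with series in
\[ H^*(Z)[z,z^{-1}]((\lambda^{-1}))[[q,y,\tau]]. \]
We write $\ff=\ff_++\ff_-$ for the splitting into non-negative and negative powers of $z$. An \emph{input} is a series $t=t_+$ whose value at $q=y=\tau=0$ contains only negative powers of $\lambda$. Curve classes $\gamma$ on $Z$ are recorded by weights $Q^\gamma$. Unless stated otherwise, $Q^\gamma=q^\beta$, where $\beta$ is the image of $\gamma$ in $X$.

Let $U$ be a direct sum of vector bundles on $Z$, on each of which $\CC^*$ acts with weight $\lambda$ or $-\lambda$. On the moduli spaces $\bar M_n(Z,\gamma)$ of genus zero stable maps, let $U^\bullet$ be the $K$-class with fiber $H^0(C,f^*U)-H^1(C,f^*U)$. With $\mathbf e$ denoting the equivariant Euler class, set
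\begin{equation}\label{jdef}
\begin{split}
J^U_Z(t)=z+t(z)+\sum_{\gamma,n}\frac{Q^\gamma}{n!}\,ev_{1*}\bigg(
&\frac{ev_1^*\mathbf e(U)}{\mathbf e(U^\bullet)}\cdot
\frac{\prod_{a=2}^{n+1}ev_a^*t(-\psi_a)}{z-\psi_1}\\
&\qquad\cdot[\bar M_{n+1}(Z,\gamma)]^{virt}\bigg),
\end{split}
\end{equation}
where unstable terms are omitted. \emph{Givental's cone} $\LL^U_Z$ is the set of these series for all inputs $t$. (Our $z$ is the $-z$ of \cite{CG}.) For $U=0$ we write $J_Z$ and $\LL_Z$.

\begin{remark}\label{triang}
Suppose that $\ff\equiv z$ modulo $q,y,\tau$. The condition $\ff\in\LL^U_Z$ prescribes the negative part of the coefficient of each monomial in $q,y,\tau$ in terms of the coefficients of its proper divisors. The non-negative parts are free. In particular, a series that satisfies the condition up to some order can be completed to a point of the cone.
\end{remark}

From now on $\CC^*$ acts on $L$ with weight $\lambda$, and trivially on $N$. We put
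\[ \xi=L+\lambda,\qquad V=N\otimes L^{-1}, \]
so that $\mathbf e(V)=e(-\xi)$. As $H^*(Z)[\lambda]=H^*(Z)[\xi]$, we can use $\xi$ as the polynomial variable.

\begin{theorem}\label{main}
Let $Y\subset X$ be any smooth subvariety, and $L$ as in the introduction. Choose $s_{\beta,k}\in H^*(X)[z][[\tau]]$ for $0\le k\le L\cdot\beta$, with $s_{0,0}=\tau$; the others may be taken to be zero. Then there are unique
\[ I_{\beta,k}\in H^*(X)[z,z^{-1}][[\tau]]\quad(k\ge0),\qquad
G_\beta(\xi)\in H^*(Y)[\xi,z,z^{-1}][[\tau]] \]
with the following properties.
\begin{enumerate}
\item[(a)] The series $F=\sum_{\beta,k}q^\beta\frac{y^k}{k!\,z^k}I_{\beta,k}$ lies on $\LL_X$. For $k\le L\cdot\beta$ the coefficient of $q^\beta y^k$ in $F_+-z$ is $s_{\beta,k}$.
\item[(b)] The series $G=\sum_\beta q^\beta G_\beta$ lies on $\LL^V_Y$, and $(G_\beta)_+$ has degree at most $L\cdot\beta$ in $\xi$.
\item[(c)] Equations (\ref{down}) and (\ref{up}) hold for all $\beta$, with $d=L\cdot\beta$.
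\end{enumerate}
\end{theorem}

We first construct the space on which $X$ and $Y$ will be compared. Let $P\to X$ be the projective completion of $L$, with sections $X_0$ and $X_\infty$. Let $W$ be the blow-up of $P$ along $Y\subset X_0$, with exceptional divisor $D=\PP(N\oplus L)$. The action of $\CC^*$ lifts to $W$ and has three fixed components:
\begin{itemize}
\item $X_\infty\cong X$, with normal bundle $L^{-1}$;
\item $\PP(L)\subset D$, which we identify with $Y$, with normal bundle $V\oplus L$;
\item the strict transform $\tilde X$ of $X_0$, with normal bundle $L-E$.
\end{itemize}
The first two are joined by the strict transform $P_Y\cong P|_Y$, whose normal bundle is $N(-D)$. The closure of any one-dimensional orbit outside $P_Y$ meets $\tilde X$.

\begin{remark}\label{avoid}
Since $L-E$ is nef, $\tilde X$ is a nef divisor on $W$. Hence a connected curve of degree zero on $\tilde X$ is either contained in $\tilde X$ or disjoint from it. We will only consider such curves. Their classes are determined by the image $\beta$ in $X$ and the degree $k$ on $D$, and we give them the weight $q^\beta y^k$. We have $k\ge0$: inside $\tilde X$ we have $k=L\cdot\beta$, and on $D\setminus\tilde X$ the normal bundle of $D$ is the pull-back of $L$. Curves in $X_\infty$ have $k=0$, curves in $Y$ have $k=L\cdot\beta$, and a fiber of $P_Y$ has weight $y$.
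\end{remark}

For $t\in H^*_{\CC^*}(W)[z][[q,y,\tau]]$ without constant term, define $J_W(t)$ by the equivariant version of (\ref{jdef}), with $U=0$ and with only these curve classes. Let $A^t$ and $B^t$ be its restrictions to $X_\infty$ and $Y$. We call a pair
\[ (a,b)\in H^*(X)[\xi]((z^{-1}))\times H^*(Y)[\xi]((z^{-1})) \]
\emph{compatible} if $i^*a\equiv b$ modulo $\xi$.

We will meet rational functions of $z$ whose denominators are products of $z$ and factors $\xi\pm jz$. Compatibility refers to their expansion at $z=\infty$. Cones and negative parts refer to their expansion in $\lambda^{-1}$, which is the expansion at $z=0$.

\begin{lemma}\label{local}
The series $A=A^t$ and $B=B^t$ have the following properties.
\begin{enumerate}
\item[(i)] Their coefficients form compatible pairs. Moreover, any compatible pair of polynomials in $z$ is the restriction of an element of $H^*_{\CC^*}(W)[z]$.
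\item[(ii)] Their coefficients are rational functions of $z$. Away from $0$ and $\infty$ they have at most simple poles, at $z=w$ for $A$ and at $z=-w$ for $B$, where $w=\xi/m$ and $m\ge1$. The residues are
\begin{align}
\Res_{z=w}A&=\frac{(-1)^{m-1}y^m}{m!^2\,w^{2m-1}}\;
i_*\Big(\prod_{j=1}^{m-1}e(-jw)\cdot B|_{z=w}\Big),\label{resA}\\
\Res_{z=-w}B&=\frac{(-1)^my^m}{m!^2\,w^{2m-1}}\;
\prod_{j=1}^{m}e(-jw)\cdot i^*A|_{z=-w}.\label{resB}
\end{align}
\item[(iii)] $A$ lies on $\LL_X^{L^{-1}}$, and $B$ lies on $\LL_Y^{V\oplus L}$ with the weights $q^\beta y^{L\cdot\beta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The coefficients of $J_W(t)$ are non-localized equivariant classes. On the $\PP^1$-bundle $P_Y$ such a class has the form $a+c\cdot D$ with $a,c\in H^*(Y)[\xi]$, and it restricts to $a$ and $a+\xi c$ on the two sections. Conversely, to realize a pair $(a,i^*a+\xi c)$, add the pull-back of $a$ to the push-forward from $D$ of the pull-back of $c$.

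(ii) and (iii) We apply virtual localization \cite{GP}. By remark \ref{avoid}, a fixed stable map that sends $x_1$ to $X_\infty$ or $Y$ avoids $\tilde X$. So each of its components either maps into $X_\infty$ or $Y$, or is an $m$-fold cover of a fiber of $P_Y$ totally ramified at both ends. These covers form a $\mu_m$-gerbe over $Y$. Their tangent lines have class $w$ at the end over $Y$, and $-w$ at the other end.

Along a fiber, $T_W$ has a filtration with quotients $T_{P_Y/Y}$, $T_Y$ and $N(-D)$. The moving part of $H^0(f^*T_W)$ comes from the first quotient and has weights $jw$ with $0<|j|\le m$. The space $H^1(f^*T_W)$ comes from the last one, and consists of copies of $N$ with weights $-jw$ for $0<j<m$. Hence a cover with both ends marked contributes
\[ \kappa_m=\frac{(-1)^m\prod_{j=1}^{m-1}e(-jw)}{m\cdot m!^2\,w^{2m}}. \]

Suppose that $x_1$ is the end over $Y$ of such a cover, so that $z-\psi_1=z+w$. The other end is an unmarked smooth point, a marked point, or a node. These three cases give the three summands of $J_W(t)$ at $z=-w$, restricted to $X_\infty$ and then pulled back to $Y$. Including the Euler class $\xi\,e(-\xi)$ of the normal bundle of $Y$, we obtain the first of the two expressions
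\begin{equation}\label{poles}
\frac{\xi\,e(-\xi)\,\kappa_m\,y^m\,i^*A|_{z=-w}}{z+w},\qquad\qquad
\frac{-\xi\,y^m\,i_*(\kappa_m\,B|_{z=w})}{z-w}
\end{equation}
as a summand of $B$. Exchanging the two ends gives the second one as a summand of $A$.

In the remaining fixed loci $x_1$ lies on a maximal connected subcurve that maps into $Y$ or $X_\infty$. There $\psi_1$ is nilpotent, so the contribution is polynomial in $z^{-1}$. This proves (ii). Each further special point of the subcurve is a marked point or a node at which a cover is attached. A marked point contributes the restriction of $t(-\psi)$. Summing over everything that can be attached at a node gives (\ref{poles}) with $z=-\psi$. So these loci add up to the last summand of (\ref{jdef}), where $U$ is the normal bundle of the fixed component and the input is $B_+-z$ or $A_+-z$. This proves (iii).
\end{proof}

We will choose $t$ so that $A^t$ and $B^t$ take the following special form.

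\begin{definition}\label{ansatz}
Given $I_{\beta,k}$ and $G_\beta$, put $d=L\cdot\beta$ and $n=k-d$, and set
\[ A_{\beta,k}=\frac{I_{\beta,k}}{k!\,z^k\prod_{j=1}^{n}(-\xi+jz)},\qquad
B_{\beta,k}=\frac{\prod_{j=0}^{n-1}e(-\xi-jz)\cdot G_\beta(\xi+nz)}{n!\,z^n\prod_{j=1}^k(\xi+jz)}. \]
For $n<0$ we set $B_{\beta,k}=0$, and we read $1/\prod_{j=1}^n$ as $\prod_{j=n+1}^0$. Let $A=\sum q^\beta y^kA_{\beta,k}$ and $B=\sum q^\beta y^kB_{\beta,k}$.
\end{definition}

\begin{lemma}\label{cones}
If $F\in\LL_X$ then $A\in\LL_X^{L^{-1}}$. If $G\in\LL^V_Y$ then $B\in\LL_Y^{V\oplus L}$ with the weights $q^\beta y^{L\cdot\beta}$.
\end{lemma}

\begin{proof}
The first statement is lemma \ref{hyper} for the line bundle $L^{-1}$ and $n(\beta,k)=k-L\cdot\beta$. For the second, consider the operator $\Sigma=e(-\xi)\exp(z\partial_\lambda)$. We have
\[ \Sigma^nG_\beta=\prod_{j=0}^{n-1}e(-\xi-jz)\cdot G_\beta(\xi+nz). \]
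By lemma \ref{shift} the series $\exp(y\Sigma/z)\sum_\beta q^\beta y^{L\cdot\beta}G_\beta$ lies on $\LL_Y^V$ with the stated weights. Applying lemma \ref{hyper} for $L$ and $n(\beta,k)=k$ turns it into $B$.
\end{proof}

\begin{lemma}\label{match}
Fix $\beta$ and $k$. Consider the conditions that $(A_{\beta,k},B_{\beta,k})$ is compatible and that (\ref{resA}) and (\ref{resB}) hold for the coefficient of $q^\beta y^k$. They always hold if $k<d$. They are equivalent to (\ref{down}) if $k=d$. They follow from (\ref{down}) and (\ref{up}) if $k>d$.
\end{lemma}

\begin{proof}
Both sides of (\ref{resA}) vanish for $m>n$. For $1\le m\le n$ substitute $\xi=mz$. The two sides become
\[ \frac{(-1)^{m-1}}{m!\,(n-m)!\,k!\,z^{n+k-1}} \]
times the two sides of equation (\ref{up}) for $I_{\beta,d+n}$.

If $n<0$ then $B_{\beta,k}=0$, and $A_{\beta,k-m}$ is divisible by $\xi+mz$ for all $0\le m\le k$. This gives compatibility and (\ref{resB}).

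Now let $n\ge0$. Both sides of (\ref{resB}) vanish for $m>k$. For $1\le m\le k$ substitute $\xi=-mz$. The two sides become
\[ \frac{(-1)^{m-1}}{m!\,(k-m)!\,n!\,z^{n+k-1}} \]
times the two sides of
\begin{equation}\label{star}
\prod_{j=m-n+1}^{m}e(jz)\cdot G_\beta\big((n-m)z\big)=\prod_{j=1}^me(jz)\cdot i^*I_{\beta,k-m}.
\end{equation}
Compatibility is equation (\ref{star}) for $m=0$. For $n=0$ these equations are exactly (\ref{down}). For $n>0$ they follow from (\ref{down}) if $m\ge n$. If $m<n$ they follow by applying $i^*$ to (\ref{up}), because $i^*i_*$ is multiplication by $e(0)$.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
Order the monomials in $q$ and $\tau$ by their total degree, using an ample class for $q$. For each of them we treat $k=0,1,2,\dots$ in turn. To simplify the notation, the index $\beta$ will stand for the whole monomial in $q$ and $\tau$.

Uniqueness follows by induction. Indeed, (a) determines $I_{\beta,k}$ for $k\le d$, and (b) determines $(G_\beta)_-$. Then (\ref{down}) determines $(G_\beta)_+$, which has degree at most $d$, and (\ref{up}) determines the remaining $I_{\beta,k}$.

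For existence we construct $t$ together with $I_{\beta,k}$ and $G_\beta$, in such a way that $(A,B)=(A^t,B^t)$. We start with the constant terms $I_{0,0}=G_0=z$. Assume that everything has been done before $(\beta,k)$. Using remark \ref{triang}, complete the known parts of $F$ and $G$ to points $F^\circ\in\LL_X$ and $G^\circ\in\LL^V_Y$. We take $F^\circ$ independent of $\lambda$ and normalized as in (a). Let $A^\circ$ and $B^\circ$ be the corresponding series of definition \ref{ansatz}. They lie on the same cones as $A^t$ and $B^t$ by lemmas \ref{local} and \ref{cones}, and have the same earlier coefficients. Hence
\begin{equation}\label{neg}
(A^t_{\beta,k})_-=(A^\circ_{\beta,k})_-,\qquad(B^t_{\beta,k})_-=(B^\circ_{\beta,k})_-.
\end{equation}
By lemma \ref{local} (i), changing the coefficient $t_{\beta,k}$ adds an arbitrary compatible pair of polynomials to $(A^t_{\beta,k},B^t_{\beta,k})$, without affecting earlier coefficients. So we can achieve equality with $(A_{\beta,k},B_{\beta,k})$ as soon as the latter pair is compatible and has the same principal parts at all finite poles.

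\emph{Case $k<d$.} Take $I_{\beta,k}$ from $F^\circ$. The principal parts agree at $z=0$ by (\ref{neg}). Lemma \ref{match} gives compatibility and agreement at the other poles.

\emph{Case $k=d$.} Again take $I_{\beta,d}$ from $F^\circ$. Neither $A_{\beta,d}$ nor $A^t_{\beta,d}$ has poles away from $0$ and $\infty$, so by (\ref{neg}) they differ by a polynomial in $\xi$ and $z$. Change $t_{\beta,d}$ so that they are equal, and then define
\[ G_\beta=B^t_{\beta,d}\cdot\prod_{j=1}^d(\xi+jz). \]
By lemma \ref{local} this is a Laurent polynomial in $z$ and a polynomial in $\xi$. The two pairs now agree, so lemma \ref{match} gives (\ref{down}). By (\ref{neg}) the difference $G_\beta-G_\beta^\circ$ has no negative part, so $G$ satisfies the cone condition at this order. We are still free to add any polynomial multiple of $\xi$ to $B^t_{\beta,d}$ without changing $A^t_{\beta,d}$. This adds any polynomial multiple of $\prod_{j=0}^d(\xi+jz)$ to $G_\beta$. By division with remainder we can therefore arrange that $(G_\beta)_+$ has degree at most $d$.

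\emph{Case $k>d$.} Define $I_{\beta,k}$ by (\ref{up}). We have to show that this agrees with the cone condition on $X$. By lemma \ref{match} the difference $A_{\beta,k}-A^t_{\beta,k}$ has no poles away from $0$ and $\infty$. Its expansion at $\infty$ shows that it is a Laurent polynomial in $z$ whose coefficients are polynomials in $\lambda$. By (\ref{neg}) its negative part is that of
\[ A_{\beta,k}-A^\circ_{\beta,k}
=\frac{I_{\beta,k}-I^\circ_{\beta,k}}{k!\,z^k}\cdot\frac1{\prod_{j=1}^{k-d}(-\xi+jz)}, \]
which contains only negative powers of $\lambda$. So this negative part is zero, and hence so is that of $(I_{\beta,k}-I^\circ_{\beta,k})/z^k$. Thus (a) holds at this order. Moreover, we have $B_{\beta,k}=B^\circ_{\beta,k}$, since $G_\beta$ is already known. So (\ref{neg}) and lemma \ref{match} give compatibility and agreement of all principal parts, which completes the induction.
\end{proof}

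The twist by $V$ can be removed by an explicit characteristic class $\Delta_V$, which is defined in (\ref{delta}) below.

\begin{corollary}[Mirror formula]\label{mirror}
Assume (\ref{pos}). Then for all $\beta$, with $d=L\cdot\beta$,
\begin{equation}\label{lagrange}
G_\beta(\xi)=\sum_{m=0}^d\frac{(-1)^m\prod_{j=1}^me(jz)\cdot i^*I_{\beta,d-m}}{m!\,(d-m)!\,z^d}
\prod_{\substack{0\le j\le d\\ j\ne m}}(\xi+jz).
\end{equation}
Condition (a) for $k\le d$, equation (\ref{lagrange}) and equation (\ref{up}) determine all $G_\beta$ recursively from the genus zero invariants of $X$ and the classical data. The series
\[ \Delta_V^{-1}\cdot\sum_\beta q^\beta G_\beta \]
lies on the untwisted cone $\LL_Y$ with the weights $Q^\gamma=q^{i_*\gamma}(-\lambda)^{-c_1(V)\cdot\gamma}$.
\end{corollary}

\begin{proof}
In genus zero the class $V^\bullet$ has rank $r+c_1(V)\cdot\gamma$. Hence the twisting factor in (\ref{jdef}) is $(-\lambda)^{-c_1(V)\cdot\gamma}(1+O(\lambda^{-1}))$. If the moduli space is not empty, (\ref{pos}) gives
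\[ -c_1(V)\cdot\gamma=(rL-c_1(N))\cdot\gamma\le L\cdot\gamma. \]
By (b), the coefficient of $q^{\beta'}$ in the input $G_+-z$ has degree at most $L\cdot\beta'$ in $\lambda$. Adding these degrees in (\ref{jdef}), we see that $(G_\beta)_-$ has degree at most $d$. So $G_\beta$ has degree at most $d$, and (\ref{lagrange}) is Lagrange's interpolation formula for the values (\ref{down}). The recursion is now clear, and the last statement is the quantum Riemann-Roch theorem recalled in the appendix.
\end{proof}

This proves part (i) of theorem \ref{intro}. For part (ii) we still have to perform the change of variables.

\begin{proof}[Proof of theorem \ref{intro} (ii)]
By (\ref{lagrange}) the series $G$ takes values in $\RR$, and $G|_{q=0}=z\exp(i^*\tau/z)$.

We claim that the classes $e(-\xi)^j\,i^*\phi$, with $j\ge0$ and homogeneous $\phi\in H^*(X)$, span $\RR$ over the field $\QQ((\lambda^{-1}))$. By Nakayama's lemma this can be checked modulo the ideal generated by $i^*H^{>0}(X)$. The quotient is generated by one Chern class $c=c_p(N)$. If $c$ is not zero there, then $e(-\xi)=(-\lambda)^r+(-\lambda)^{r-p}c+O(c^2)$ is a generator as well. This proves the claim.

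Choose a basis among these classes, and let $\DD_a$ be the corresponding operators $\Sigma^j\circ z\partial_\phi$, where $\partial_\phi$ differentiates with respect to $\tau$. They commute, and they are admissible in the sense of the appendix. So with new formal variables $x_a$ the series
\[ \tilde G=\Big(\exp\big(\textstyle\sum_ax_a\DD_a/z\big)\,G\Big)\Big|_{\tau=0} \]
lies on $\LL^V_Y$. It is known, and it takes values in $\RR$. At $q=x=0$ its derivatives $\partial\tilde G/\partial x_a$ are the classes
\[ v_a=\prod_{l=0}^{j-1}e(-\xi-lz)\cdot i^*\phi. \]
Their determinant with respect to a homogeneous basis of $\RR$ is a homogeneous polynomial in $\lambda$ and $z$ that does not vanish at $z=0$. It is therefore a unit in $\QQ[z]((\lambda^{-1}))$. Order by order in $q$ and $x$ we can thus find scalar series $c_a(z)$, without negative powers of $z$, such that
\[ z\sum_ac_a(z)\frac{\partial\tilde G}{\partial x_a}=z+\sigma+O(z^{-1}) \]
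for some $\sigma$ with values in $\RR$. By property (T) of the appendix the left hand side lies on the cone, so it equals $J^V_Y(\sigma)$. At $q=0$ we have $\sigma=\sum_ax_av_a|_{z=0}+O(x^2)$. Hence $x\mapsto\sigma$ is an invertible change of variables; this is the mirror transformation.

We now know $J^V_Y(\sigma)$ for general $\sigma\in\RR$, and it takes values in $\RR$. By (T) again, the series $z\sum_ac_a(z)\,\partial J^V_Y/\partial\sigma_a$ lie on the cone. By the formal implicit function theorem, every input with values in $\RR$ arises for suitable $\sigma$ and $c_a$. So $J^V_Y(t)$ is known and takes values in $\RR$ for all such inputs. Finally, $\Delta_V$ has coefficients in $\RR$ and is $1$ modulo $\lambda^{-1}$. Quantum Riemann-Roch therefore gives the same conclusion for $J_Y(t)$, whose coefficients are the invariants in question.
\end{proof}

\section{Examples}\label{sec-ex}

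\begin{example}[Hypersurfaces]
Let $Y$ be a nef hypersurface and $L=\OO(Y)$. Then (\ref{pos}) holds, $e(x)=x+Y$, and $V$ is trivial, so that $\LL^V_Y=\LL_Y$. Write $J_X(\tau)=\sum q^\beta J_\beta$ and put
\[ I_{\beta,k}=J_\beta\prod_{j=d-k+1}^{d}(Y+jz),\qquad G_\beta=i^*J_\beta\prod_{j=1}^d(Y+jz). \]
These classes satisfy (\ref{down}) and (\ref{up}). The series $F=\sum q^\beta(1+y)^{Y/z+Y\cdot\beta}J_\beta$ lies on $\LL_X$ by the divisor equation. As $G_\beta$ is constant in $\xi$, we have solved the recursion of corollary \ref{mirror} for a suitable choice of the $s_{\beta,k}$. Hence $G\in\LL_Y$, which is the theorem of \cite{CG} and \cite{C} for hypersurfaces.

If $-K_Y$ is nef and $\tau=0$, homogeneity gives $G=g_0z+g_1+O(z^{-1})$ with a scalar series $g_0$ and with $g_1$ in $H^{\le2}(Y)$. So $G=g_0J_Y(g_1/g_0)$. After applying the divisor equation, pushing forward to $X$ and setting $z=1$, this is the mirror formula of \cite{Ga}.
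\end{example}

\begin{example}[Pfaffian threefolds]
Let $Y\subset\PP^6$ be a Calabi-Yau threefold of degree $c$ that is cut out by cubics and has $\chi(\OO_Y(1))=7$. Here $r=3$, $L=3H$ and $c_1(N)=7H$, so theorem \ref{intro} determines its genus zero invariants in all degrees. Let us compute the number $n_1$ of lines, working at $\tau=0$.

By Riemann-Roch we have $c_2(N)\cdot H=bc$ with $b=23-84/c$. In all intersection numbers with powers of $H$ we may thus replace $e(x)$ by $p(H,x)$, where
\[ p(h,x)=x^3+7hx^2+bh^2x+ch^3. \]
By (\ref{up}) the part of $F$ of degree zero is $z\Phi(H)$, with
\[ \Phi(h)=\sum_k\frac{y^k}{k!\,z^k}\prod_{j=0}^{k-1}p(h,-jz). \]
The equation $z\partial_y\Phi=p(h,-zy\partial_y)\Phi$ shows recursively that $z\log\Phi$ lies in $\QQ[h,z][[y]]$. So by the appendix $\Phi(H+zq\partial_q)$ preserves $\LL_X$. We apply it to $J_X(0)=z+qz(H+z)^{-7}+\cdots$ and find that, for a suitable choice of the $s_{1,k}$,
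\[ I_{1,k}=\frac z{(H+z)^7}\prod_{j=0}^{k-1}p(H+z,-jz)\qquad(0\le k\le3). \]
In particular $G_1$ is homogeneous of degree $3$. Its component in $H^4(Y)$ has negative part $\xi^2z^{-1}ev_*[\bar M_1(Y,1)]^{virt}$ by (b), and its non-negative part is linear in $\xi$. We can therefore extract $n_1$ by a second difference.

Set $z=1$, $a_j=p(H,j)$ and $u_j=p(1+H,-j)$. By (\ref{down}) the values of $(1+H)^7G_1$ at $\xi=0,-1,-2$ are $u_0u_1u_2$, $a_1u_0u_1$ and $a_1a_2u_0$. Hence $n_1$ is the coefficient of $H^2$ in
\[ \frac c2\cdot\frac{u_0u_1u_2-2a_1u_0u_1+a_1a_2u_0}{(1+H)^7}. \]
For $c=14$ the numerator is $28+336H+1652H^2+\cdots$. The results for the complete intersection of type $(2,2,3)$ and for the Pfaffian threefolds of degrees $13$ and $14$ are as follows.
\begin{center}
\begin{tabular}{|c|c|c|c|}\hline
$c$&12&13&14\\\hline
$n_1$&720&647&588\\\hline
\end{tabular}
\end{center}
The first number is classical, and the other two agree with those in \cite{K} and \cite{R}, \cite{T}. We have not used the Pfaffian structure. Note that for $c=13$ the bundle $N$ does not even extend topologically to $\PP^6$, since $b$ is not an integer.
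\end{example}

The next two examples prove the last two assertions of theorem \ref{intro}.

\begin{example}[Ample normal bundles]\label{surf}
Let $S$ be the blow-up of $\PP^2$ in three general points, with line class $h$ and exceptional curves $C_1,C_2,C_3$. Consider the classes
\[ H=10h-C_1-4C_2-4C_3,\qquad H'=10h-5C_1-2C_2-2C_3. \]
On the six boundary curves of the toric surface $S$ they have degrees $1,4,4,5,5,2$ and $5,2,2,3,3,6$. So both are very ample, and general projections give two embeddings $S\subset\PP^5$ with ample normal bundles.

We have $H^2=H'^2=67$ and $H\cdot K_S=H'\cdot K_S=-21$. Hence the reflection of $H^2(S,\QQ)$ in $H-H'$ fixes $K_S$ and sends $H$ to $H'$. It identifies the classical data of the two embeddings, where $L$ is the same large multiple of the hyperplane class. The condition on $\RR$ holds, as it does for every surface. But the first embedding contains exactly one line, the $(-1)$-curve $C_1$, and the second contains none. Their invariants of degree one are therefore $1$ and $0$.
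\end{example}

\begin{example}[Optimality of the constant]
We first treat $r=1$. Blow up $\PP^5$ along the first surface of example \ref{surf}, with exceptional divisor $E$. Choose $a\ge4$ so large that $aH-E$ is very ample, for both surfaces. Let $X$ be the intersection of two general members of $|aH-E|$, and let $Y=X\cap E$. Then $X$ is a smooth threefold with $K_X=(2a-6)H$, and $Y$ is a smooth irreducible surface.

The fibers of $Y\to S$ are points or lines, so this map is the blow-up of finitely many distinct points. Having a line over a given point is a condition of codimension two on the two equations, so these points avoid $C_1$. The exceptional lines have degree $-1$ on $Y$ and hence normal bundle $\OO(-1)^2$ in $X$. They are the only irreducible curves in $X$ of degree zero on $H$.

Construct $Y'\subset X'$ in the same way from the second surface. By the Lefschetz theorems $H^*(X)$ is generated by $H$ and $E$. The intersection numbers and Chern classes of $X$, as well as the number of exceptional lines, depend only on $a$, $H^2$, $H\cdot K_S$, $K_S^2$ and $c_2(S)$. Moreover, $E|_Y=K_Y-K_X|_Y$. So the reflection of example \ref{surf} identifies the classical data of the two pairs.

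The genus zero invariants of $X$ and $X'$ agree as well. If $H\cdot\beta>0$ they vanish, because $\bar M_0(X,\beta)$ has negative virtual dimension. If $H\cdot\beta=0$ they depend only on the cohomology ring and on the number and class of the exceptional lines. However, in the class of $C_1$ the invariant of $Y$ is $1$, whereas $Y'$ contains no curve of degree one at all.

Now let $r\ge1$ and $\epsilon>0$. Take for $L$ a multiple of $aH-E$ so large that, on both threefolds, $L-Y$ is globally generated and $Y+\epsilon L$ is ample. Let $X_r$ be the projective completion of $L^{\oplus(r-1)}$ over $X$, and embed $Y$ in its zero section. The line bundle $L_r=L\otimes\OO(1)$ is globally generated, restricts to $L$ on the zero section, and its sections cut out $Y$. The normal bundle of $Y$ in $X_r$ is $N=\OO(Y)|_Y\oplus L|_Y^{\oplus(r-1)}$. Its Chern classes come from $X_r$, and
\[ c_1(N)-(r-1-\epsilon)L_r|_Y=(Y+\epsilon L)|_Y \]
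is ample. The genus zero invariants of a split projective bundle are determined by those of the base, its cohomology ring, and the Chern classes of the summands (\cite{Br}, \cite{IK}). So $Y\subset X_r$ and $Y'\subset X'_r$ have the same classical data and the same ambient invariants, while the invariants of $Y$ and $Y'$ differ.
\end{example}

\appendix

\section{Two lemmas on Givental's cones}

We begin with the facts about cones that we use. For $\ell=\pm\lambda$ let
\begin{equation}\label{delta}
\Delta_\ell(x)=\exp\sum_{n\ge1}\frac{(-1)^{n-1}}{n(n+1)}\,\frac{z^n}{\ell^n}
\Big(\mathrm B_{n+1}\big(1+\tfrac xz\big)-\mathrm B_{n+1}(1)\Big),
\end{equation}
where the $\mathrm B_n$ are the Bernoulli polynomials. For a bundle $U'$ of weight $\ell$ with non-equivariant Chern roots $x_j$ we set $\Delta_{U'}=\prod_j\Delta_\ell(x_j)$. The \emph{quantum Riemann-Roch theorem} (\cite{CG}, see also \cite{CCIT}) states that multiplication by $\Delta_{U'}$ is a bijection from $\LL^U_Z$ with the weights $Q^\gamma\ell^{-c_1(U')\cdot\gamma}$ to $\LL_Z^{U\oplus U'}$ with the weights $Q^\gamma$.

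For integers $n\ge0$ we have $\Delta_\ell(nz)=\prod_{j=1}^n(1+jz/\ell)$. The coefficients of $\Delta_\ell(x)$ are polynomials in $x$, so the following identities can be checked at $x=nz$:
\begin{align}
\ell\,\Delta_\ell(x+z)&=(\ell+x+z)\,\Delta_\ell(x),\label{d1}\\
(\ell+x)\,\Delta_{\ell-z}(x)&=\ell\,(1-z/\ell)^{-x/z}\,\Delta_\ell(x).\label{d2}
\end{align}

Let $T_\ff$ be the tangent space of a cone at a point $\ff$. It has the following property (\cite{CG}, \cite{Gi2}).
\begin{itemize}
\item[(T)] We have $\ff\in zT_\ff\subset T_\ff$, and every element of $zT_\ff$ whose non-negative part is $z$ plus an input lies on the cone. Over the scalar series without negative powers of $z$, the space $T_\ff$ is generated by the partial derivatives of $J(\sigma)$ at some input $\sigma$ independent of $z$.
\end{itemize}
Call a continuous operator commuting with $z$ \emph{admissible} if it maps every $T_\ff$ to itself, also after further formal variables have been adjoined. Scalars and $z$ are admissible, and so are products and convergent sums of admissible operators.

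Let $\partial$ be a derivation of the scalars with $\partial Q^\gamma=(x\cdot\gamma)Q^\gamma$ for a divisor class $x$ with scalar coefficients. Then $z\partial+x$ is admissible for $\LL_Z$. Indeed, by the divisor equation it acts on the generators in (T) as $z$ times a derivative with respect to $\sigma$, and the quantum differential equation expresses the result in terms of the generators. If $\partial\lambda=0$ the operator commutes with $\Delta_U$, so it is admissible for $\LL^U_Z$ too.

If $\DD$ is admissible, the vector field $\ff\mapsto\DD\ff/z$ is tangent to the cone by (T). So its formal flow $\exp(\epsilon\DD/z)$ preserves the cone. We may put $\epsilon=1$ if $\DD$ is topologically nilpotent. In all our applications this is ensured by a factor $\lambda^{-1}$, $y$ or $x_a$. This principle is taken from \cite{CG} and \cite{CCIT}; see also \cite{Gi3} and \cite{IK}. Our first lemma is the hypergeometric modification of these papers, in the form in which we need it.

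\begin{lemma}\label{hyper}
Let $U'$ be a line bundle of weight $\ell$ with $c_1(U')=x$. Let $n(\beta,k)$ be an integral linear function, and let $\theta$ be the derivation that multiplies $q^\beta y^k$ by $n(\beta,k)$. Assume that $\theta Q^\gamma=(x\cdot\gamma)Q^\gamma$. Then dividing the coefficient of $q^\beta y^k$ by $\prod_{j=1}^{n(\beta,k)}(\ell+x+jz)$ maps $\LL^U_Z$ into $\LL_Z^{U\oplus U'}$.
\end{lemma}

\begin{proof}
By (\ref{d1}) this operation equals $\Delta_\ell(x)\circ\ell^{-\theta}\circ\Delta_\ell(x+z\theta)^{-1}$. The operator $x+z\theta$ is admissible, and $z\log\Delta_\ell(x)$ lies in $\ell^{-1}\QQ[x,z][[\ell^{-1}]]$. So the factor on the right preserves $\LL^U_Z$. The factor in the middle is a substitution that changes the weights to $Q^\gamma\ell^{-x\cdot\gamma}$. The claim now follows from quantum Riemann-Roch.
\end{proof}

\begin{lemma}\label{shift}
If the weights $Q^\gamma$ do not depend on $\lambda$, then $\Sigma=e(-\xi)\exp(z\partial_\lambda)$ is admissible for $\LL_Y^V$. In particular $\exp(y\Sigma/z)$ preserves this cone.
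\end{lemma}

\begin{proof}
The bundle $V$ has weight $\ell=-\lambda$, and $e(-\xi)=\prod_j(\ell+x_j)$ in terms of its Chern roots. Applying (\ref{d2}) to each root gives
\[ \Delta_V^{-1}\,\Sigma\,\Delta_V=\ell^r\,(1+z/\lambda)^{-c_1(V)/z}\exp(z\partial_\lambda)
=\ell^r\exp\big(z\partial_\lambda-c_1(V)/\lambda\big). \]
By quantum Riemann-Roch we have to show that this is admissible for $\LL_Y$ with the weights $Q^\gamma\ell^{-c_1(V)\cdot\gamma}$. The derivation $\partial_\lambda$ multiplies these weights by $-c_1(V)\cdot\gamma/\lambda$. Hence $z\partial_\lambda-c_1(V)/\lambda$ is admissible. It lowers the degree in $\lambda$, so its exponential converges and is admissible as well.
\end{proof}

\end{document}
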